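\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cal}[1]{\mathcal{#1}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ded}{\operatorname{ded}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\alg}{\mathrm{alg}}

\title{Stable expansions by entire functions need not be quasiminimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T'$ be a complete theory with infinite models in a finite relational language. We construct an entire function $f$ such that $(\C,+,\cdot,f)$ defines an uncountable set of real numbers and interprets a model of $T'$ on a quotient of that set. The structure inherits $\lambda$-stability and NIP from $T'$. Hence Koiran's question, whether expansions of the complex field by unary entire functions are quasiminimal, has a negative answer even for $\omega$-stable expansions. We also construct an entire function that defines $\R$.
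\end{abstract}

\maketitle

\section{Introduction}

An uncountable structure is \textbf{quasiminimal} if each definable subset of its universe is countable or co-countable. For an entire function $f:\C\to\C$, write $\C_f$ for $(\C,+,\cdot,f)$. Zilber conjectured that $\C_{\exp}$ is quasiminimal. Koiran asked whether the complex field remains quasiminimal even after all unary entire functions have been added (see \cite{Dm,GK} for background). The restriction to one variable is needed, because a Fatou--Bieberbach map $\C^2\to\C^2$ has an image that is open and not dense. We consider the question under an additional tameness hypothesis:
\begin{center}
\emph{Is $\C_f$ quasiminimal for every entire function $f$,\\ at least when its theory is $\omega$-stable?}
\end{center}
It is not. In fact, an uncountable set of reals carrying a prescribed theory can be built into an entire function, at no cost in stability beyond that of the prescribed theory.

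\begin{thmA}
Let $T'$ be a complete theory with infinite models in a finite relational language. Then there is an entire function $f$ such that
\begin{enumerate}
\item $\C_f$ defines an uncountable closed set $P\subseteq\R$,
\item $\C_f$ interprets a model of $T'$ on a quotient of $P$,
\item for every infinite $\lambda$, the structure $\C_f$ is $\lambda$-stable if $T'$ is,
\item $\C_f$ is NIP if $T'$ is.
\end{enumerate}
Such functions are dense among entire functions for locally uniform convergence.
\end{thmA}

\noindent Taking for $T'$ the theory of an infinite set answers the question.

\begin{thmB}
There is an entire function $f$ such that $\C_f$ is $\omega$-stable and not quasiminimal.
\end{thmB}

\noindent A stable structure defines neither $\R$ nor $\mathbb Z$. So there is also no dichotomy saying that an entire function either is quasiminimal or defines $\R$. The second alternative does occur.

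\begin{thmC}
There is an entire function $f$ such that $\C_f$ defines $\R$. Moreover, $f$ can be chosen so that the definable sets of $\C_f$ are exactly the projective sets.
\end{thmC}

\noindent These theorems contrast with several positive results. Wilkie \cite{Wi} and Koiran \cite{Ko} showed that Liouville functions realize the $\omega$-stable theory of a generic function studied by Zilber \cite{Zi}. Dmitrieva \cite{Dm} proved that entire generic functions are quasiminimal. Gallinaro and Kirby \cite{GK} proved quasiminimality for complex powers, and Bays and Kirby \cite{BK} reduced Zilber's conjecture to exponential-algebraic closedness. We also recall, but have not been able to confirm, a recent announcement (by S.~Dembner, we believe) of a non-quasiminimal entire function obtained by holomorphic approximation. We therefore claim no priority for the bare negative answer to Koiran's question, or for any overlap of that work with Theorem C. We know of no earlier counterexample with a stable or NIP theory, and of no precedent for Theorem A among entire functions.\newline

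\noindent The idea behind Theorem A comes from Hieronymi, Nell and Walsberg \cite{HNW}. They fuse an arbitrary theory with an o-minimal one by placing it on the quotient $P/E$ of an independent set $P$. The ambient structure imposes no relations on $P$, so a back-and-forth argument shows that the fusion is as tame as the inserted theory. In \cite{HNW} the set $P$ and the relations on it are new predicates. Here they have to be defined by a holomorphic function.

We take $P$ to be an algebraically independent union of Cantor sets, one for each element of a countable model of $T'$. Independence lets us code all relations on $P$ by one closed set $Z\subseteq\C^2$. We then build entire curves $F_0,F_1:\C\to\C^2$ such that the values omitted by $F_0(s)-F_1(t)$ are exactly the points of $Z$, and such that the curves are generic in every other respect. Values are omitted by means of Kusakabe's theorem \cite{Ku} on complements of polynomially convex sets. The main difficulty is to do this while solving all remaining systems of equations, for all complex parameters. The back-and-forth argument then uses Hrushovski's predimension method \cite{Hr}, as in \cite{Zi}, over the base $P$.

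\subsection*{Open questions} Our construction gives no control of growth and says nothing about $\exp$.\newline

\noindent\textbf{1.} Can the function in Theorem B or Theorem C have finite order?\newline

\noindent\textbf{2.} Which closed subsets of $\C^2$ are the omitted values of a difference of two entire curves?

\subsection*{Notation} Definable means definable with parameters. We write $\td(X/k)$ for the transcendence degree of $k(X)$ over $k$, and $D_r$ for the closed disc of radius $r$ about $0$. A \textbf{pair} $F=(F_0,F_1)$ consists of two $\C^2$-valued maps of one variable. It \textbf{avoids} $Z\subseteq\C^2$ \textbf{on} $K_0\times K_1$ if $F_0(s)-F_1(t)\notin Z$ for all $s\in K_0$ and $t\in K_1$. A \textbf{graph point} of \textbf{colour} $j\in\{0,1\}$ is a triple $(x,F_j(x))$. We call $x$ its \textbf{abscissa} and $F_j(x)$ its \textbf{value}. Graph points of different colours count as distinct. The same words are used over other fields.

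\section{Omitting finitely many values}

In this section we prove the approximation result on which both constructions rest. We first specify the equations that a generic pair should solve. Write points of affine $3n$-space as $(x_1,y_1,\dots,x_n,y_n)$, where $x_i$ is one coordinate and $y_i$ consists of two. We call $(x_i,y_i)$ the $i$-th \textbf{block}.

\begin{defn}
A \textbf{system} of size $n\geq1$ over an algebraically closed field of characteristic $0$ consists of a map $\chi:\{1,\dots,n\}\to\{0,1\}$ and polynomials $h_0,\dots,h_n$ in $3n$ variables such that $W=\{h_1=\dots=h_n=0,\ h_0\neq0\}$ has the following properties.
\begin{itemize}
\item[(S1)] $W$ is non-empty and irreducible, and $dh_1,\dots,dh_n$ are linearly independent at each point of $W$. In particular, $\dim W=2n$.
\item[(S2)] The projection of $W$ to any $m$ blocks has dimension at least $2m$.
\item[(S3)] No $x_i$ is constant on $W$, and $x_i\neq x_j$ everywhere on $W$ if $i\neq j$ and $\chi(i)=\chi(j)$.
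\end{itemize}
We denote the system by $W$ as well. It \textbf{forces} a point $z$ if $y_i-y_j=z$ identically on $W$ for some $i,j$ with $\chi(i)=0$ and $\chi(j)=1$. A \textbf{solution} for a pair $F$ is a point of $W$ with $y_i=F_{\chi(i)}(x_i)$ for all $i$. If there is one, then $F$ \textbf{solves} $W$.
\end{defn}

\noindent By multiplying $h_0$ with another polynomial, we can shrink a system so that it misses a given proper closed subset. The \textbf{shape} of a system consists of $n$, $\chi$ and a bound on the degrees of the $h_i$. We identify systems of a given shape with their tuples of coefficients. Dimension and irreducibility are definable in algebraically closed fields. Hence the set of these tuples and the relation ``$W$ forces $z$'' are constructible over $\Q$.

Over $\C$, a solution is \textbf{nondegenerate} if the $n$ functions of $x_1,\dots,x_n$ obtained by substituting $y_i=F_{\chi(i)}(x_i)$ in $h_1,\dots,h_n$ have invertible Jacobian there. Nondegenerate solutions \emph{persist}: a nearby one exists after any sufficiently small change of the coefficients of the system and any sufficiently small holomorphic change of $F$ on fixed discs about the abscissae.

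\subsection{Generic rational pairs}
Fix $d$. A tuple $v\in\C^{5(d+1)}$ lists the coefficients of polynomial maps $a_0,a_1:\C\to\C^2$ and $b:\C\to\C$ of degree at most $d$. Let $F^v=(a_0/b,a_1/b)$, defined where $b\neq0$. Polynomial pairs are the case $b=1$.

\begin{lem}\label{lem:count}
Let $k\subseteq\C$ be a field containing the coefficients of $b$, and let $u$ list the coefficients of $a_0,a_1$. Suppose that $\td(u/k)\geq4(d+1)-l$. Then every set $G$ of at most $d+1$ graph points of $F^v$ satisfies
\[
\td(G/k)\geq 2|G|-l+\td(G/k(u)).
\]
\end{lem}
\begin{proof}
By Lagrange interpolation, $G$ imposes $2|G|$ independent linear equations over $k(G)$ on $u$. Hence
\[
\td(u/k)+\td(G/k(u))=\td(G/k)+\td(u/k(G))\leq\td(G/k)+4(d+1)-2|G|.\qedhere
\]
\end{proof}

\noindent The next lemma is an analogue of the existence theorem for generic plane curves in \cite{CHKP}.

\begin{lem}\label{lem:solve}
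Let $W$ be a system of size $n$ over an algebraically closed field $k\subseteq\C$. Suppose that $d\geq2n(l+1)$ and $\td(v/k)\geq5(d+1)-l$. Then $W$ has a nondegenerate solution for $F^v$.
\end{lem}
\begin{proof}
Let $U$ be the set of all tuples for which the conclusion fails. It is constructible over $k$, and it is closed by persistence. So it is Zariski closed. It is also a cone. It suffices to show that $U$ has codimension greater than $l$.

Let $\Theta$ be the tangent space of $W$ at a general point. By (S2) and generic smoothness, its projection to any $m$ blocks has dimension at least $2m$. Hence its intersection with the sum of any $m$ blocks has dimension at most $2n-2(n-m)=2m$. The image of that sum in $\C^{3n}/\Theta$ therefore has dimension at least $m$. By Rado's theorem on independent transversals \cite{Ra}, we can choose one vector from each block so that the chosen vectors are independent modulo $\Theta$. This is an open condition, so we can take the $i$-th vector to be $(1,\eta_i)$. The point is then a nondegenerate solution for every $F$ with
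\begin{equation}\label{eq:jet}\tag{$*$}
F_{\chi(i)}(x_i)=y_i,\qquad F'_{\chi(i)}(x_i)=\eta_i\qquad(i=1,\dots,n).
\end{equation}

By (S3) we can choose $l+1$ such points of $W$ with pairwise disjoint sets of abscissae. Let $\Lambda$ be the vector space of all $(a_0,a_1,b)$ such that, for each of these points and each $i$,
\[
a_{\chi(i)}(x_i)=b(x_i)y_i,\qquad a_{\chi(i)}'(x_i)=b'(x_i)y_i+b(x_i)\eta_i.
\]
By Hermite interpolation, every $b$ of degree at most $d$ occurs in a member of $\Lambda$. If $b$ vanishes at no abscissa of one of our points, then \eqref{eq:jet} holds for that point. So for every member of $U\cap\Lambda$, the polynomial $b$ vanishes at $l+1$ distinct abscissae. Thus $U\cap\Lambda$ lies in finitely many subspaces of codimension $l+1$ in $\Lambda$. Every component of $U$ meets $\Lambda$ at the origin, so the affine dimension theorem shows that $U$ has codimension at least $l+1$.
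\end{proof}

\subsection{Approximation}

\begin{fact}\label{fact:oka}
Let $L\subseteq\C^2$ be compact and polynomially convex, and let $K\subseteq\C$ be compact with connected complement. Every holomorphic map from a neighbourhood of $K$ to $\C^2\setminus L$ is a uniform limit on $K$ of holomorphic maps $\C\to\C^2\setminus L$.
\end{fact}

\noindent Indeed, $\C^2\setminus L$ is an Oka manifold by Kusakabe \cite{Ku}. The given map is defined on a neighbourhood of $K$ consisting of finitely many disjoint closed Jordan domains. It extends continuously from there to $\C$, since $\C^2\setminus L$ is connected. Now the Oka principle with approximation \cite[Theorem 5.4.4]{Fo} applies.

\begin{lem}\label{lem:push}
Let $Z\subseteq\C^2$ be finite, and let $K_0,K_1\subseteq D_r$ be compact with connected complements. Suppose that $F_j$ is holomorphic near $K_j$ and that $F$ avoids $Z$ on $K_0\times K_1$. Then there are entire pairs that avoid $Z$ on $D_r^2$ and whose $j$-th members are arbitrarily close to $F_j$ on $K_j$.
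\end{lem}
\begin{proof}
We may assume $Z\neq\emptyset$. Call a polynomial map $B:\C\to\C^2$ \emph{general} if only finitely many $(s,t)$ with $s\neq t$ satisfy $B(s)-B(t)\in Z-Z$. Suppose $B$ has positive degree and coefficients algebraically independent over $k=\Q(Z)$. The two graph points given by such $(s,t)$ have transcendence degree at most $4$ over $k$. By Lemma \ref{lem:count} they are algebraic over a fixed countable field. A countable constructible set is finite, so $B$ is general. Thus general maps are dense among polynomial maps.

We claim that $L=B(K)+Z$ is polynomially convex if $B$ is general and $K$ is compact with connected complement. The map $\beta:\C\times Z\to\C^2$ given by $\beta(t,z)=B(t)+z$ is finite, and it is injective off a finite set. So it is the normalization of its image, which is an algebraic curve and hence contains the hull $\widehat L$. From the conductor we obtain a non-zero polynomial $c$ such that, for every polynomial $g$, the function $(t,z)\mapsto c(t)g(t)$ is the pullback of a polynomial on $\C^2$. If $t\notin K$ and $c(t)\neq0$, Runge's theorem gives $g$ with $|c(t)g(t)|>\sup_K|cg|$, and so $\beta(t,z)\notin\widehat L$. Thus $\widehat L\setminus L$ is finite. By the Oka--Weil theorem, the function that is $0$ on $L$ and $1$ on $\widehat L\setminus L$ is a uniform limit of polynomials. Therefore $\widehat L=L$. The same proof applies to $B(K)-Z$.

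Approximate $F_1$ on $K_1$ by a general $B$, so closely that $F_0(K_0)$ misses $B(K_1)+Z$. By Fact \ref{fact:oka} and the claim, $F_0$ is approximated on $K_0$ by an entire map that misses $B(K_1)+Z$. Approximate this map on $D_r$ by a general $A$, so closely that $A(D_r)$ still misses $B(K_1)+Z$. Then $B(K_1)$ misses $A(D_r)-Z$. By Fact \ref{fact:oka} again, $B$ is approximated on $K_1$ by an entire map $\tilde B$ that misses $A(D_r)-Z$. The pair $(A,\tilde B)$ is as required.
\end{proof}

\begin{prop}\label{prop:step}
Let $Z\subseteq\C^2$ be finite, let $F$ be an entire pair avoiding $Z$ on $D_r^2$, and let $\varepsilon>0$. Let $\Cal C$ be a compact set of systems of finitely many shapes, none of which forces a point of $Z$. Then there are $\tilde r\geq r+1$, $\delta>0$ and an entire pair $\tilde F$ within $\varepsilon$ of $F$ on $D_r$ such that every entire pair within $\delta$ of $\tilde F$ on $D_{\tilde r}$
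\begin{enumerate}
\item avoids the closed $\delta$-neighbourhood of $Z$ on $D_{\tilde r}^2$,
\item solves every system in $\Cal C$.
\end{enumerate}
\end{prop}
\begin{proof}
By iteration we may assume that there is one shape, say of size $n$ and with $l$ coefficients. Write $W_c$ for the system with coefficients $c\in\Cal C\subseteq\C^l$. Put $\mu=3l+1$. Choose $d\geq2n\mu(l+1)$ and a tuple $v$, algebraically independent over $\Q(Z)$, such that $F^v$ is defined and within $\varepsilon/2$ of $F$ on $D_r$, and avoids $Z$ on $D_r^2$. In this proof, graph points are those of $F^v$.

Call $(s,F^v_0(s))$ and $(t,F^v_1(t))$ \emph{partners} if $F^v_0(s)-F^v_1(t)\in Z$. A graph point is \emph{bad} if it has a partner. As in the proof of Lemma \ref{lem:push}, Lemma \ref{lem:count} shows that there are finitely many bad points. We will remove them along slits, while keeping a solution of every $W_c$.\newline

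\noindent\textbf{Step 1: solutions without bad points.} Fix $c\in\Cal C$. Shrink $W_c$ so that $y_i-y_j\notin Z$ whenever $\chi(i)=0$ and $\chi(j)=1$. In the product of $\mu$ copies of this system, require in addition that blocks $(x,y)$ and $(x',y')$ from different copies satisfy
\[
x\neq x',\qquad y-y'\notin Z\cup(-Z)\cup(Z-Z).
\]
These are non-empty open conditions by (S2) and (S3). So after shrinking we have a system of size $n\mu$ over $\Q(Z,c)^{\alg}$. Lemma \ref{lem:solve} applies to it. We obtain $\mu$ nondegenerate solutions of $W_c$ with disjoint sets of abscissae. Being isolated, they are algebraic over $\Q(Z,c,v)$.

At most $l$ of these solutions contain a bad point. Otherwise take $l+1$ of them, a bad point in each, and a partner of each chosen point. By the conditions just imposed, the partners are distinct and belong to none of the $\mu$ solutions. Let $G$ consist of these partners and the graph points of the $l+1$ solutions, so that $|G|=(l+1)(n+1)$. Let $k$ be generated by $Z$, $c$ and the coefficients of the denominator of $F^v$. Each solution contributes at most $2n$ to $\td(G/k)$. Each partner contributes at most $1$ more, through its abscissa. Thus
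\[
\td(G/k)\leq(l+1)(2n+1)=2|G|-l-1,
\]
contradicting Lemma \ref{lem:count}.\newline

\noindent\textbf{Step 2: slits.} For $j=0,1$, let $\Omega_j$ consist of the zeros of the denominator and of those abscissae of bad points of colour $j$ that lie outside $D_r$. For $w\in\Omega_0\cup\Omega_1$ define
\[
\gamma_w(\rho)=w\Big(1+\rho+\sqrt{-1}\sum_{\nu=1}^{2l+1}\theta_{w,\nu}\rho^\nu\Big)\qquad(\rho\geq0).
\]
Here the real numbers $\theta_{w,\nu}$ are algebraically independent over the field $k_0$ generated by the real and imaginary parts of $Z$ and $v$. Each slit $\gamma_w$ is closed, connected, unbounded and disjoint from $D_r$. Let $\Sigma_j$ be the union of the slits with $w\in\Omega_j$. These sets do not depend on $c$.

Fix $c$ again, and let $k_1$ be the algebraic closure of $k_0(\operatorname{Re}c,\operatorname{Im}c)$. This field is closed under conjugation and contains $\Omega_0$, $\Omega_1$ and the abscissae from Step 1. If $x=\gamma_w(\rho)\in k_1$ with $\rho>0$, then $\rho=\operatorname{Re}(x/w)-1$ lies in $k_1$, and
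\[
\sum_\nu\theta_{w,\nu}\rho^\nu=\operatorname{Im}(x/w)
\]
is a linear equation for $\theta$ over $k_1$. By the Vandermonde determinant, any $2l+1$ distinct such $x$ give independent equations. Since $\td(k_1/k_0)\leq2l$, there are at most $2l$ such $x$. As $\mu=3l+1$, one of the solutions from Step 1 has neither a bad point nor an abscissa of this kind. It satisfies $x_i\notin\Sigma_{\chi(i)}$ for all $i$.\newline

\noindent\textbf{Step 3: approximation.} By Step 2, persistence and compactness of $\Cal C$, there are $\eta>0$ and compact sets $H_j\subseteq\C\setminus\Sigma_j$ with the following property: an entire pair solves all of $\Cal C$ if its $j$-th member is within $\eta$ of $F^v_j$ on $H_j$ for $j=0,1$. For large $\tilde r$ and small $\kappa>0$, the set
\[
K_j=\{x\in D_{\tilde r}:\dist(x,\Sigma_j)\geq\kappa\}
\]
contains $D_r\cup H_j$. Its complement is connected, and $F^v_j$ is holomorphic near it. Of any two partners, one has its abscissa outside $D_r$. Hence $F^v$ avoids $Z$ on $K_0\times K_1$. Lemma \ref{lem:push} gives an entire pair $\tilde F$ that avoids $Z$ on $D_{\tilde r}^2$, with $\tilde F_j$ within $\min(\varepsilon,\eta)/2$ of $F^v_j$ on $K_j$. By compactness of $D_{\tilde r}^2$, every sufficiently small $\delta$ works.
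\end{proof}

\section{The fusion}

Let $T'$ be as in Theorem A, and fix a model of $T'$ with universe $\{1,2,\dots\}$. Put $X_i=\{i\}\times2^\omega$ for $i\geq0$. Let $X$ be the disjoint union of these Cantor spaces, with a compatible metric, and put $X_{\leq n}=X_0\cup\dots\cup X_n$. Define relations on $X$ by
\[
R_1=\bigcup_{i\geq1}X_i,\qquad R_2=\bigcup_{i\geq1}X_i^2,
\]
and let $R_3,\dots,R_q$ be the preimages of the relations of our model under the map $R_1\to\{1,2,\dots\}$ that sends $X_i$ to $i$. The spare piece $X_0$ will supply generic elements. For a function $e$ defined on a subset of $X$, put
\begin{equation}\label{eq:code}\tag{$\dagger$}
Z(e)=\Big\{\Big(\sum_i2^{i-1}e(\xi_i),\ j\Big)\ :\ 1\leq j\leq q,\ (\xi_1,\xi_2,\dots)\in R_j\Big\},
\end{equation}
where the $\xi_i$ range over the domain of $e$.

\begin{prop}\label{prop:construction}
There are an entire pair $F$ and a continuous injection $e:X\to\R$, with $e\geq i$ on $X_i$, such that
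\begin{enumerate}
\item $\td(A\cup G/\Q)\geq|A|+2|G|$ for all finite $A\subseteq e(X)$ and all finite sets $G$ of graph points,
\item $F$ avoids $Z(e)$ on $\C^2$,
\item $F$ solves every system over $\C$ that forces no point of $Z(e)$.
\end{enumerate}
The pair $F$ can be taken arbitrarily close to a given entire pair on a given disc.
\end{prop}
\begin{proof}
The systems of one shape fall into finitely many semialgebraic sets on each of which, for each $(i,j)$, the difference $y_i-y_j$ either is never constant, or is always constant with a value that depends continuously on the system. Semialgebraic sets are $\sigma$-compact. So the set of all systems is an increasing union of sets $\Cal S_n$, each a finite union of compact subsets of such pieces.

List as $Y_1,Y_2,\dots$ all varieties $Y\subseteq\C^{a+3m}$ over $\Q$ with $\dim Y<a+2m$, where $a,m\geq0$, each together with a choice of $a$, $m$ and colours for the $m$ blocks.

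We construct entire pairs $F^{(n)}$, locally constant functions $e_n:X_{\leq n}\to\R$, increasing radii $r_n\geq n$, and numbers $0<\delta_n\leq2^{-n}$. Say that $(F,e)$ is \emph{$n$-close} if $F$ is entire, $|F-F^{(n)}|\leq\delta_n$ on $D_{r_n}$, and $|e-e_n|\leq\delta_n$ on $X_{\leq n}$. Let $\Cal C_n$ be the compact set of systems in $\Cal S_n$ all of whose forced points have distance at least $1/n$ from $Z(e_n)$. For $n\geq1$ we arrange that every $n$-close $(F,e)$ is $(n-1)$-close and satisfies the following.
\begin{itemize}
\item[(a$_n$)] $F$ avoids $Z(e|X_{\leq n})$ on $D_{r_n}^2$, and $e\geq i$ on $X_i$ for $i\leq n$.
\item[(b$_n$)] $F$ solves every system in $\Cal C_n$.
\item[(c$_n$)] None of $Y_1,\dots,Y_n$ contains a tuple $(e(\xi_1),\dots,e(\xi_a),g_1,\dots,g_m)$ in which the $\xi_i\in X_{\leq n}$ are pairwise at distance at least $1/n$, the $g_i$ are graph points of the specified colours with abscissae in $D_n$, and abscissae of the same colour are pairwise at distance at least $1/n$.
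\end{itemize}
Start with the given pair and disc, with $e_0=1$ and with a small $\delta_0$. Then (a$_0$) holds.

Suppose stage $n-1$ is complete. Partition $X_{\leq n}$ into finitely many clopen sets of diameter less than $1/n$, each contained in one $X_i$, and such that $e_{n-1}$ is constant on those in its domain. Choose $e_n$ constant on these sets, with algebraically independent values, and within $\delta_{n-1}/2$ of $e_{n-1}$ on $X_{\leq n-1}$. On $X_n$, take its values larger than both $n+1$ and the maximum of $|F^{(n-1)}_0(s)-F^{(n-1)}_1(t)|$ on $D_{r_{n-1}}^2$. By this choice and (a$_{n-1}$), the pair $F^{(n-1)}$ avoids the finite set $Z(e_n)$ on $D_{r_{n-1}}^2$.

Apply Proposition \ref{prop:step} to $Z(e_n)$ and $\Cal C_n$ with $\varepsilon=\delta_{n-1}/4$, obtaining $r_n=\tilde r$, $\delta$ and $\tilde F$. Let $F^{(n)}$ be a polynomial pair of large degree within $\min(\delta,\delta_{n-1})/4$ of $\tilde F$ on $D_{r_n}$, with coefficients algebraically independent over the values of $e_n$. By Lemma \ref{lem:count}, the tuples in (c$_n$) formed from $(F^{(n)},e_n)$ have transcendence degree at least $a+2m$. They therefore lie outside the relevant varieties. They also form compact sets. Hence all requirements hold once $\delta_n$ is small enough.

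The sequence converges to some $(F,e)$ that is $n$-close for every $n$, and $e$ is continuous. Conditions (c$_n$) give the injectivity of $e$ and statement (1). Conditions (a$_n$) give (2). The set $Z(e)$ is closed, because it is a locally finite union of compact sets. If a system forces no point of $Z(e)$, then its finitely many forced points have positive distance from $Z(e)$. Every point of $Z(e_n)$ is within a fixed multiple of $\delta_n$ of $Z(e)$. So the system belongs to $\Cal C_n$ for large $n$, and (b$_n$) gives (3).
\end{proof}

\noindent Fix such $F$ and $e$, and identify $X$ with its image under $e$. Put $P=R_1$, $E=R_2$, $S=X_0$ and $Z=Z(e)$.

\begin{prop}\label{prop:interpret}
The relations $R_1,\dots,R_q$ are definable in $(\C,+,\cdot,F)$. In particular, this structure defines the uncountable closed set $P\subseteq\R$ and interprets a model of $T'$ on $P/E$.
\end{prop}
\begin{proof}
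The equation $y_1-y_2=z$, with $\chi(1)=0$ and $\chi(2)=1$, is a system of size $2$ that forces only $z$. By Proposition \ref{prop:construction}, the set $Z$ is therefore the complement of $\{F_0(s)-F_1(t):s,t\in\C\}$. So $Z$ and $P=\{x:(x,1)\in Z\}$ are definable. Since $P$ is linearly independent over $\Q$, a tuple $(p_1,\dots,p_a)$ from $P$ is determined by $\sum_i2^{i-1}p_i$. If $a$ is the arity of $R_j$, the tuple thus lies in $R_j$ exactly when $(\sum_i2^{i-1}p_i,j)\in Z$.
\end{proof}

\noindent Let $\Cal L$ be the language of rings together with $R_1,\dots,R_q$ and the four coordinate functions of $F$. In any $\Cal L$-structure put $P=R_1$ and $E=R_2$, and define $Z$ by \eqref{eq:code} with $e$ the identity. Let $T^*$ be the theory in the language $\Cal L\cup\{S\}$ of algebraically closed fields of characteristic $0$ satisfying the following schemata.
\begin{itemize}
\item[(T1)] $\td(A\cup G/\Q)\geq|A|+2|G|$ for all finite $A\subseteq P\cup S$ and all finite sets $G$ of graph points.
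\item[(T2)] $F_0(s)-F_1(t)\notin Z$ for all $s,t$.
\item[(T3)] $F$ solves every system that forces no point of $Z$.
\item[(T4)] $S$ is infinite and disjoint from $P$. The relation $E$ is an equivalence relation on $P$ with infinite classes, and $R_3,\dots,R_q$ are $E$-invariant relations on $P$ that make $P/E$ a model of $T'$.
\end{itemize}
We have constructed a model of $T^*$ on $\C$. The analysis that follows uses only these axioms.

\subsection{Strong subfields}
Let $\lambda$ be infinite. Let $M$ be a $\lambda^+$-saturated model of $T^*$ such that $\Cal P=(P,R_2,\dots,R_q)$ is strongly $\lambda^+$-homogeneous. Every completion of $T^*$ has such a model, for instance a special model of large cofinality. For $Y\subseteq M$, write $\langle Y\rangle=\Q(P\cup Y)^{\alg}$.

A graph point lies \textbf{in} a subfield if all its coordinates do, and \textbf{outside} it otherwise. An algebraically closed subfield $k\supseteq P$ is \textbf{strong} if
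\[
\td(G/k)\geq2|G|
\]
for every finite set $G$ of graph points outside $k$. It is \textbf{small} if $\td(k/\Q(P))\leq\lambda$. By (T1), the fields $\langle\emptyset\rangle$ and $\langle S\rangle$ are strong and contain no graph points. It follows that a small field contains at most $\lambda$ graph points. The union of a chain of strong fields is strong.

\begin{lem}\label{lem:hull}
Let $k$ be strong and let $c$ be a finite tuple. Choose a finite set $G$ of graph points outside $k$ that minimizes the non-negative integer $\td(cG/k)-2|G|$. Then $k(c,G)^{\alg}$ is strong, and its graph points are those of $k$ together with $G$.
\end{lem}
\begin{proof}
Let $H$ be a finite set of graph points outside $k$ that is disjoint from $G$. Comparing $G$ with $G\cup H$ gives $\td(H/k(c,G))\geq2|H|$. Both assertions follow.
\end{proof}

\noindent With $c$ empty, the lemma applies to every $G$ outside $k$ with $\td(G/k)=2|G|$. By iterating the lemma, we also see that every set of size at most $\lambda$ lies in a small strong field.

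Call $c\in M\setminus k$ \textbf{generic} over a strong field $k$ if $\td(G/k(c))\geq2|G|$ for every finite set $G$ of graph points outside $k$. In that case $k(c)^{\alg}$ is strong and has the same graph points as $k$.

\begin{lem}\label{lem:generic}
There is a generic element over every small strong field $k$.
\end{lem}
\begin{proof}
Starting from $\langle S\rangle$ and applying Lemma \ref{lem:hull} at most $\lambda$ times, we get a strong field $k^+\supseteq k\cup S$ with at most $\lambda$ graph points. The set $S$ is algebraically independent over $P$ and has more than $\lambda$ elements. So some $c\in S$ is transcendental over the field generated by $k$ and the graph points in $k^+$. Let $G$ be a finite set of graph points outside $k$. Let $G_1$ be its part in $k^+$ and $G_2$ the rest. Then
\[
\td(G/k(c))\geq\td(G_1/k(c))+\td(G_2/k^+)=\td(G_1/k)+\td(G_2/k^+)\geq2|G|.\qedhere
\]
\end{proof}

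\subsection{Back-and-forth system}
Let $\Cal I$ be the set of field isomorphisms $\sigma:k\to k'$ between small strong fields such that
\begin{itemize}
\item[(i)] $\sigma$ restricts to an automorphism of $\Cal P$,
\item[(ii)] for each colour, $\sigma$ maps the graph points in $k$ onto the graph points in $k'$.
\end{itemize}
By (i), every such $\sigma$ permutes $Z$.

\begin{prop}\label{prop:bnf}
The set $\Cal I$ has the back-and-forth property. Consequently each of its members is $\Cal L$-elementary.
\end{prop}
\begin{proof}
Members of $\Cal I$ preserve the field operations, the $R_j$ and the graphs of $F_0$ and $F_1$. So the second assertion follows from the first. Since $\Cal I$ is closed under inverses, it suffices to extend a given $\sigma:k\to k'$ to a given $c\in M\setminus k$.

If $c$ is generic over $k$, send it to an element generic over $k'$, which exists by Lemma \ref{lem:generic}, and extend to the algebraic closures. Otherwise there is a finite set $G$ of graph points outside $k$ with
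\[
\td(G/k(c))<2|G|\leq\td(G/k).
\]
Then $\td(G/k)=2|G|$ and $c\in k(G)^{\alg}$. We show by induction on $|G|$ that, whenever $\td(G/k)=2|G|$, some member of $\Cal I$ extends $\sigma$ to $k(G)^{\alg}$. Let $G$ be non-empty.\newline

\noindent\textbf{Case I:} some $g\in G$ has its abscissa $x$ in $k$. Let $g'$ be the graph point of the same colour with abscissa $\sigma(x)$. By (ii) it lies outside $k'$. As $k$ and $k'$ are strong, $\td(g/k)=\td(g'/k')=2$. So $\sigma$ extends to an isomorphism $k(g)^{\alg}\to k'(g')^{\alg}$ that sends $g$ to $g'$. It belongs to $\Cal I$ by Lemma \ref{lem:hull}. Now apply the induction hypothesis to $G\setminus\{g\}$ over $k(g)^{\alg}$.\newline

\noindent\textbf{Case II:} no abscissa of $G$ lies in $k$. Enumerate $G$ as $g_1,\dots,g_n$. Its locus over $k$ is irreducible of codimension $n$, and it satisfies (S2) because $k$ is strong. Some dense open part of this locus is therefore a system $W$ over $k$, and $G$ is a solution of $W$. The points forced by $W$ lie in $k^2$, and by (T2) none lies in $Z$. Hence $\sigma(W)$ forces no point of $Z$.

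Excluding finitely many possible abscissae from $\sigma(W)$ leaves a system with the same forced points. There are at most $\lambda$ graph points in $k'$. So by (T3) and saturation, $\sigma(W)$ has a solution $G'$ that consists of $n$ distinct graph points outside $k'$. Since $k'$ is strong, $\td(G'/k')=2n$. Thus $G'$ is a generic point of $\sigma(W)$ over $k'$, and $\sigma$ extends to an isomorphism $k(G)^{\alg}\to k'(G')^{\alg}$ that sends $G$ to $G'$. It belongs to $\Cal I$ by Lemma \ref{lem:hull}.
\end{proof}

\section{Preservation of stability and NIP}

We keep $\lambda$ and $M$ as above. Let $s(\lambda)$ be the supremum of the numbers of complete types of finite tuples over sets of size at most $\lambda$ in models of $T'$. Note that $s(\lambda)\geq\lambda$. The independence of $P$ now lets us lift automorphisms of $\Cal P$ to members of $\Cal I$.

\begin{prop}\label{prop:types}
Over a subset of $M$ of size at most $\lambda$, there are at most $s(\lambda)$ complete $\Cal L$-types in one variable.
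\end{prop}
\begin{proof}
Let $k$ be a small strong field containing the given set. Choose $Y\subseteq k$ of size at most $\lambda$ that contains the given set and the coordinates of all graph points in $k$, and such that $k=\langle Y\rangle$. Choose $P_0\subseteq P$ of size at most $\lambda$ such that every finite tuple from $Y$ has the same transcendence degree over $\Q(P_0)$ as over $\Q(P)$. Put $\ell=\Q(Y\cup P_0)^{\alg}$. Then $P\setminus P_0$ is algebraically independent over $\ell$.

For $c\in M$, choose and enumerate a set $G$ as in Lemma \ref{lem:hull}. Choose a finite tuple $p$ of distinct elements of $P\setminus P_0$ with $\td(cG/\ell(p))=\td(cG/k)$. Then $P\setminus(P_0\cup p)$ is algebraically independent over $\ell(c,G,p)$. Attach to $c$ the following data:
\begin{itemize}
\item the colours of the members of $G$,
\item the field-theoretic type of $(c,G,p)$ over $\ell$,
\item the type of $p$ over $P_0$ in $\Cal P$.
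\end{itemize}
There are at most $\lambda$ possibilities for the first two items. Since all $E$-classes are infinite, the third is determined by the type of the image of $p$ in $P/E$ over the image of $P_0$. So there are at most $s(\lambda)$ possibilities in all.

Suppose that $(c,G,p)$ and $(c',G',p')$ give the same data. Take an automorphism $\tau$ of $\Cal P$ that fixes $P_0$ pointwise and sends $p$ to $p'$. By the independence noted above, the isomorphism $\ell(c,G,p)\to\ell(c',G',p')$ over $\ell$ and the map $\tau$ have a common extension
\[
\sigma:k(c,G)^{\alg}\to k(c',G')^{\alg}.
\]
It fixes the graph points in $k$, because they lie in $\ell$, and it sends $G$ to $G'$. By Lemma \ref{lem:hull} it belongs to $\Cal I$. By Proposition \ref{prop:bnf}, the elements $c$ and $c'$ have the same $\Cal L$-type over $\ell$. Since $M$ is $\lambda^+$-saturated, the bound follows.
\end{proof}

\noindent It remains to pass from several functions to one.

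\begin{lem}\label{lem:merge}
Let $f_0,\dots,f_{N-1}$ be entire and put $f(x)=\sum_{j<N}x^jf_j(x^N)$. Then $\C_f$ and $(\C,+,\cdot,f_0,\dots,f_{N-1})$ have the same definable sets. Every entire function has this form.
\end{lem}
\begin{proof}
For $w\neq0$ we have $f_j(w)=\frac1N\sum_{x^N=w}x^{-j}f(x)$. For the last assertion, group the terms of the Taylor series by their exponent modulo $N$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Let $f$ be obtained by Lemma \ref{lem:merge} from the four coordinate functions of the pair $F$ in Proposition \ref{prop:construction}. The last assertions of those two results show that such $f$ are dense. Statements (1) and (2) of Theorem A follow from Proposition \ref{prop:interpret}. If $T'$ is $\lambda$-stable, then $s(\lambda)=\lambda$, so Proposition \ref{prop:types} gives (3).

For (4) we use Shelah's method of counting types together with absoluteness. Recall that $\ded\lambda$ is the supremum of the numbers of cuts in linear orders of size $\lambda$. A countable NIP theory has at most $(\ded\lambda)^{\aleph_0}$ types of finite tuples over a set of size $\lambda$. A theory with the independence property has $2^\lambda$ types in one variable over some set of size $\lambda$ (see \cite[Chapter 2]{Si}). So Proposition \ref{prop:types} proves that the $\Cal L$-reduct of every completion of $T^*$ inherits NIP from $T'$, provided that $(\ded\aleph_1)^{\aleph_0}<2^{\aleph_1}$. By Mitchell \cite{Mi}, this inequality can be forced over any model of GCH. In particular it can be forced over $L[x]$, where $x$ is a real coding $T'$ and the complete theory of our model of $T^*$. For complete countable theories, NIP is an arithmetical property and hence absolute. This proves (4).

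For Theorem B, let $T'$ be the theory of an infinite set. Then $\C_f$ is $\omega$-stable, while $P$ and $\C\setminus P$ are both uncountable.
\end{proof}

\section{Proof of Theorem C}

We now omit two thin sets whose sum contains an interval. They arise by distributing blocks of binary digits, as in Erd\H os's proof that every real number is a sum of two Liouville numbers \cite{Er}.

\begin{proof}[Proof of Theorem C]
We construct integers $0=m_0<m_1<\cdots$, entire pairs $F^{(n)}$, radii $r_n$ and numbers $\delta_n>0$. The odd and the even indices will give two separate convergent sequences. Put
\[
J_n=\bigcup\{(m_{i-1},m_i]\cap\mathbb Z\ :\ 1\leq i\leq n,\ i\equiv n\bmod 2\},
\]
and let $Y_n$ be the finite set of sums $\sum_{j\in J}2^{-j}$ with $J\subseteq J_n$. Let $\Cal C_n$ be the compact set of systems $y_1-y_2=(z,0)$, with colours $0$ and $1$, where $|z|\leq n$ and $\dist(z,[0,1])\geq1/n$.

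Start with $m_1=1$. For $n=-1,0$, put $r_n=\delta_n=1$ and let $F^{(n)}$ be a constant pair avoiding $[0,1]\times\{0\}$. At stage $n\geq1$, the integer $m_n$ is known and $F^{(n-2)}$ avoids $Y_n\times\{0\}$ on $D_{r_{n-2}}^2$. Proposition \ref{prop:step} gives $r_n\geq r_{n-2}+1$, a number $\delta_n\leq\delta_{n-2}/2$ and a pair $F^{(n)}$ within $\delta_{n-2}/2$ of $F^{(n-2)}$ on $D_{r_{n-2}}$ with the following property. Every entire pair within $\delta_n$ of $F^{(n)}$ on $D_{r_n}$ solves all of $\Cal C_n$ and avoids the closed $\delta_n$-neighbourhood of $Y_n\times\{0\}$ on $D_{r_n}^2$. Choose $m_{n+1}>m_n$ with $2^{-m_{n+1}}<\delta_n$. Whatever $m_{n+2}$ will be, each point of $Y_{n+2}$ is within $2^{-m_{n+1}}$ of $Y_n$. So the hypothesis of stage $n+2$ will hold.

Let $F^{\mathrm{odd}}$ be the limit of the $F^{(n)}$ with $n$ odd. For each odd $n$, it is within $\delta_n$ of $F^{(n)}$ on $D_{r_n}$. Put
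\[
O^{\mathrm{odd}}=\{z\in\C\ :\ F^{\mathrm{odd}}_0(s)-F^{\mathrm{odd}}_1(t)\neq(z,0)\text{ for all }s,t\in\C\}.
\]
Since $F^{\mathrm{odd}}$ solves $\Cal C_n$ for all odd $n$, we have $O^{\mathrm{odd}}\subseteq[0,1]$. If $J$ is any subset of the union of the $J_n$ with $n$ odd, then $\sum_{j\in J}2^{-j}$ is within $\delta_n$ of $Y_n$ for every odd $n$. This sum therefore lies in $O^{\mathrm{odd}}$. Define $F^{\mathrm{even}}$ and $O^{\mathrm{even}}$ in the same way. Splitting binary expansions gives
\[
[0,1]\subseteq I:=O^{\mathrm{odd}}+O^{\mathrm{even}}\subseteq\R.
\]
Hence a complex number $x$ is real if and only if $x$ or $1/x$ belongs to $I\cup(-I)$.

Use Lemma \ref{lem:merge} to merge $\exp$ and the eight coordinate functions of $F^{\mathrm{odd}}$ and $F^{\mathrm{even}}$ into one entire function $f$. Then $\C_f$ defines $\R$. It also defines $\mathbb Z$, as the set of $a$ with $a\ker(\exp)\subseteq\ker(\exp)$. The sets definable in $(\R,+,\cdot,\mathbb Z)$ are exactly the projective sets \cite[37.6]{Ke}, and the graph of $f$ is among them. Identifying $\C$ with $\R^2$ gives the second assertion.
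\end{proof}

\end{document}
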